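\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\PI{(P_{\rm I})}
\def\p{\partial}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\vt}{\vartheta}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Res}{\mathop{\rm Res}}

\begin{document}

\title[Analytic 2-parameter $\tau$-function of Painlev\'e I]
{Analytic 2-parameter $\tau$-function for the first Painlev\'e equation\\[.5em]
---Borel summability and resurgence\\ of the topological recursion---}
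\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Iwaki's formal 2-parameter $\tau$-function for the first Painlev\'e equation is Borel summable, that the resulting Fourier series converges everywhere, and that every Painlev\'e~I transcendent is obtained in this way. This settles Iwaki's conjectures on Borel summability and on the Voros connection formula. We also prove that the topological recursion partition function is resurgent, with the Stokes automorphism predicted by Iwaki and Mari\~no. The summability theorem holds for hyperelliptic spectral curves of any genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gamayun--Iorgov--Lisovyy \cite{GIL} found that the general $\tau$-function of the sixth Painlev\'e equation is a Fourier series whose coefficients are shifts of a single conformal block. For the \emph{first Painlev\'e equation}
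\[
\PI~:~\hbar^2\frac{d^2q}{dt^2}=6q^2+t,
\]
a formula of this kind was conjectured in \cite{BLMST}. Following ideas of \cite{BE,EM}, Iwaki \cite{I} constructed one by the \emph{topological recursion} \cite{EO} on the curves
\begin{equation}\label{curve}
y^2=4x^3+2tx+u(t,\nu),\qquad \nu=\frac1{2\pi i}\oint_A y\,dx .
\end{equation}
Let $Z=\exp\sum_g\hbar^{2g-2}F_g$ be the partition function and $\psi_\pm$ the wave functions of \eqref{curve}. He proved that
\begin{equation}\label{fourier}
\tau=\sum_{k\in\bZ}e^{2\pi ik\rho/\hbar}Z(t,\nu+k\hbar),\qquad
\Psi_\pm=\frac1\tau\sum_{k\in\bZ}e^{2\pi ik\rho/\hbar}(Z\psi_\pm)(x,t,\nu+k\hbar)
\end{equation}
are a formal $\tau$-function of $\PI$ and formal solutions of its isomonodromy system.

This theorem does not produce any actual function. To compute Stokes multipliers, Iwaki conjectured that $Z$ and $\psi_\pm$ are Borel summable and obey the Voros connection formula, and he assumed that \eqref{fourier} converges after summation \cite[\S5]{I}. The same hypotheses underlie the formula of Iwaki--Mari\~no \cite{IM} for the Stokes automorphism of $Z$, and they are still assumed in the recent work \cite{IT}. So the following question has remained open.
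\begin{quote}
Do the series \eqref{fourier} represent the actual Painlev\'e transcendents, and what are the singularities of the Borel transform of $Z$?
\end{quote}

We answer it here. The \emph{Stokes curves} of phase $\vt\in\bR$ are the curves ${\rm Im}\,e^{-i\vt}\int_e^xy\,dx=0$ issuing from the finite branch points $e$. A \emph{Stokes segment} is a Stokes curve joining two such points. We call $\vt$ \emph{regular} if there is no Stokes segment of phase $\vt$. Let $A,B$ be any symplectic basis of cycles, and for $\gamma=mA+nB$ put
\begin{equation}\label{IMD}
I_\gamma=\oint_\gamma y\,dx,\qquad
M_\gamma=(-1)^{m+n}e^{2\pi i(m\nu-n\rho)/\hbar},\qquad
D_\gamma=\frac{2\pi im\nu}{\hbar}+n\hbar\frac{\p}{\p\nu}.
\end{equation}

\begin{mainthm}[Theorems \ref{thm:sum}, \ref{thm:voros}, \ref{thm:global}, \ref{thm:stokes} and \ref{thm:res}]\hspace{0pt}
\begin{itemize}
\item[(i)] In every regular direction, $Z$ is Borel summable, and so is $\psi_\pm$ on each Stokes region. The sums of $\psi_\pm$ satisfy the Voros connection formula.
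\item[(ii)] The Borel sums of $Z$ and $Z\psi_\pm$ extend to entire functions of $(t,\nu)$ and $(x,t,\nu)$. With these functions inserted, both sums in \eqref{fourier} converge for all $(x,t,\nu,\rho)$. They give a $\tau$-function of $\PI$ and solutions of the isomonodromy system, with Stokes multipliers
\[
s_\ell=-i\sum_C M_{\gamma_C}.
\]
Here $C$ runs over the Stokes curves with the $\ell$-th asymptotic direction and $\gamma_C$ is the closed lift of $C$. Every solution of $\PI$ arises in this way.
\item[(iii)] The Borel transform of $Z$ is endlessly continuable, and all its singularities lie over periods $I_\gamma$. If there is exactly one Stokes segment of phase $\vt$, with closed lift $\gamma$, the lateral Borel sums satisfy
\[
\cS_{\vt-0}Z=\exp\Bigl(\frac1{2\pi i}\sum_{k\ge1}\frac{1+kD_\gamma}{k^2}\,e^{-kD_\gamma}\Bigr)\,\cS_{\vt+0}Z .
\]
\item[(iv)] Let $Q(x)dx^2$ be any rational quadratic differential with at least one zero, only simple zeros and no simple pole. In every regular direction the partition function of $y^2=Q(x)$ is Borel summable, and its discrete Fourier transform, summed term by term, converges for all $\rho$.
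\end{itemize}
\end{mainthm}

The main step is to write $\tau$ as a formal Fredholm series. Its kernel is the Szeg\H o kernel of the spectral curve, and its measure is an explicit one on the Stokes curves, whose moments are the affine coordinates of the Kontsevich--Witten $\tau$-function. When the integrals are read as actual integrals, the series converges and is the Borel sum.

We now comment on earlier work and on the ideas taken from it.
\begin{enumerate}
\item The formal theorem of \cite{I} was extended to general spectral curves in \cite{EGF,EGFMO,MO}. A factorial upper bound for $F_g$, which gives convergence of the Borel transform near the origin, is proved in \cite{BEG}.
\item Summability was known for some curves of genus $0$. These include the hypergeometric curves, where $F_g$ is explicit \cite{IKT}, and the curves of the $0$-parameter Painlev\'e solutions. For the latter, the direct monodromy problem is solved in \cite{AMNO}; see also \cite{Six}.
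\item Iorgov--Iwaki--Lisovyy--Zhuravlov \cite{IILZ} showed that the $\tau$-function normalized by the closed form of Lisovyy--Roussillon \cite{LR} has a Fourier expansion of the shape \eqref{fourier}. We use this form and their quasi-periodicity argument. What we add is that the Fourier coefficient is the Borel sum of $Z$.
\item Hao--Neitzke \cite{HN} proposed regularized Fredholm determinants on spectral networks as formulas for $\tau$-functions. They expected a relation to Borel summation and asked whether Airy models could replace their regularization. Our construction follows this suggestion. The formal computation in \S\ref{ss:formal} is close to the proofs of KP integrability of the non-perturbative differentials in \cite{ABDKS1,ABDKS2}.
\item The formula in (iii) is due to \cite{IM}, where it is derived under the above hypotheses; see also \cite{CLT}. As there, we compare Stokes multipliers across a mutation of the type studied in \cite{DDP}.
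\end{enumerate}

In \S\ref{sec:review} we fix notation and recall the formal theory. Part (iv) is proved in \S\ref{sec:sum}, parts (i) and (ii) in \S\ref{sec:main}, and part (iii) in \S\ref{sec:res}. Open problems are listed in \S\ref{sec:open}. Two auxiliary results are proved in the appendices.

\section{Brief review of $\PI$ and its formal solutions}\label{sec:review}

\subsection{Isomonodromy system}\label{ss:lax}
Put $p=\hbar\,dq/dt$ and $H=p^2/2-2q^3-tq$, so that $dH/dt=-q$. A $\tau$-function is defined by $\hbar^2\p_t\log\tau=H$. The isomonodromy system is
\begin{equation}\label{lax}
\Bigl[\hbar^2\p_x^2-\frac{\hbar}{x-q}(\hbar\p_x-p)-(4x^3+2tx+2H)\Bigr]\Psi=0,\qquad
\hbar\p_t\Psi=\frac{(\hbar\p_x-p)\Psi}{2(x-q)} .
\end{equation}
It is equivalent to a traceless $2\times2$ system with coefficients polynomial in $x$. Its solutions are entire in $x$ and satisfy
\begin{equation}\label{teq}
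\hbar^2\p_t^2\Psi=(x+2q)\Psi .
\end{equation}
For two solutions, $[f,g]:=\hbar(f_xg-fg_x)/(4(x-q))$ is constant.

Let $|\arg\hbar-\vt|<\pi/2$, and let $d_\ell$ be the direction $\arg x=2(\vt+\pi\ell)/5$, $\ell\in\bZ$. There is a unique solution with
\[
Y_\ell\sim x^{-1/4}\exp\Bigl(-\frac{(-1)^\ell}{\hbar}\bigl(\tfrac45x^{5/2}+tx^{1/2}\bigr)\Bigr)\qquad(x\to\infty\text{ along }d_\ell).
\]
The \emph{Stokes multipliers} $s_\ell=s_{\ell+5}$ are defined by $Y_{\ell-1}=Y_{\ell+1}+s_\ell Y_\ell$. Passing to the variables $\hbar^{-2/5}x$, $\hbar^{-4/5}t$, $\hbar^{-2/5}q$ reduces everything to $\hbar=1$, $\vt=0$ and preserves the $s_\ell$. We use two classical facts (see \cite{FIKN,KK} and \cite[\S2]{IILZ}).
\begin{itemize}
\item[(F1)] Every solution of $\PI$ is meromorphic on $\bC$. At a pole, $q=\hbar^2(t-t_0)^{-2}+O(1)$ and $H=\hbar^2(t-t_0)^{-1}+O(1)$.
\item[(F2)] The $s_\ell$ do not depend on $t$, and they give a bijection from the set of solutions onto
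\[
\cM=\{s\in\bC^{\bZ/5}\ :\ 1+s_{\ell-1}s_\ell+is_{\ell+2}=0\ \text{ for all }\ell\}.
\]
The solution $q(t;s)$ is meromorphic on $\bC\times\cM$, its poles are locally holomorphic functions of $s$, and $Y_\ell$ is holomorphic away from them.
\end{itemize}

\subsection{Topological recursion}
Let $Q$ be as in part (iv) of the Main Theorem. Let $\Sigma$ be the compact curve $y^2=Q(x)$, of genus $h$, with involution $z\mapsto\bar z$ and symplectic basis $A_i,B_i$. Let $r_j$ be the points over the zeros of $Q\,dx^2$. We write $\fu$, $\Pi$, $E$ and $\theta(v)=\sum_{k\in\bZ^h}e^{2\pi ik\cdot v+\pi ik\cdot\Pi k}$ for the Abel map, the period matrix, the prime form and the theta function.

Put $W_{0,1}=y\,dx$ and $W_{0,2}=d_zd_{z'}\log E(z,z')$. With the conventions of \cite{I},
\[
W_{g,n+1}(z_0,J)=\sum_j\Res_{z=r_j}\frac{\int_{\bar z}^zW_{0,2}(z_0,\cdot)}{4W_{0,1}(z)}
\Bigl[W_{g-1,n+2}(z,\bar z,J)+{\sum}'W_{g_1,|J_1|+1}(z,J_1)W_{g_2,|J_2|+1}(\bar z,J_2)\Bigr].
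\]
The primed sum is over $g_1+g_2=g$ and $J_1\sqcup J_2=J$, omitting terms with $W_{0,1}$. For $g\ge2$,
\[
F_g=W_{g,0}=\frac1{2-2g}\sum_j\Res_{z=r_j}W_{g,1}(z)\int_{r_j}^zy\,dx .
\]
For a path or cycle $c$, set
\[
\cG(c)=\exp\Bigl(\sum_{n\ge0,\ 2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\int_c\!\cdots\!\int_cW_{g,n}\Bigr).
\]
We consider the following power series in $\hbar$, whose coefficients are entire in $v\in\bC^h$:
\begin{align*}
T(v)&=\sum_{k\in\bZ^h}e^{2\pi ik\cdot v+\pi ik\cdot\Pi k}\,\cG(k\cdot B),\\
K(z,z';v)&=\frac1{E(z,z')}\sum_{k\in\bZ^h}e^{2\pi ik\cdot(v+\fu(z)-\fu(z'))+\pi ik\cdot\Pi k}\,\cG(k\cdot B+[z',z]).
\end{align*}
Here $z,z'$ lie on the universal cover of $\Sigma$.

Let $2\pi i\nu$ and $2\pi i\phi$ be the vectors of $A$- and $B$-periods of $y\,dx$. The variational formula $\p_{\nu_i}W_{g,n}=\oint_{B_i}W_{g,n+1}$ of \cite{EO} and Taylor expansion give
\begin{equation}\label{tauT}
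\tau=\sum_{k\in\bZ^h}e^{2\pi ik\cdot\rho/\hbar}Z(\nu+k\hbar)=e^{F_0/\hbar^2+F_1}\,T(v),\qquad v=\frac{\phi+\rho}\hbar .
\end{equation}
This is the meaning of the formal Fourier series. As in \cite{I}, $v$ is treated as an independent variable when expanding in $\hbar$.

\subsection{The formal $\tau$-function of $\PI$}
We take $(t,\nu)$ in a small polydisc around a point $(t_*,\nu_*)$ at which \eqref{curve} is smooth. Then $x=\wp(z)$ and $y=\wp'(z)$, with periods $\omega_\gamma=\oint_\gamma dx/y$, and
\[
E(z,0)=\frac{\omega_A\theta_{11}(z/\omega_A)}{\theta_{11}'(0)},\quad F_0=\frac{tu}5+\pi i\nu\phi,\quad F_1=-\frac1{12}\log(\omega_A^6\Delta),\quad \p_t\phi=\frac1{\omega_A},
\]
where $\Delta$ is the discriminant. Let $S(z)$ be the odd primitive of $y\,dx$. As $z\to0$ we have $z\sim-x^{-1/2}$ and $S=\frac45x^{5/2}+tx^{1/2}+o(1)$. For a choice of branches of $z(x)$ and $y^{1/2}$, the wave functions are
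\[
\psi_\pm=-\frac{\sqrt2\,e^{\pm S(z)/\hbar}}{y^{1/2}E(z,0)}\,\frac{\cG([0,\pm z])}{\cG(0)} .
\]
The expansion which gave \eqref{tauT} now gives
\begin{equation}\label{chi}
\Psi_\pm=\pm y^{-1/2}\chi(\pm z),\qquad \chi(z)=-\sqrt2\,e^{S(z)/\hbar}\,\frac{K(z,0;v)}{T(v)} .
\end{equation}
The quasi-periodicity of $\theta_{11}$, the vanishing of the $A$-periods of $W_{g,n}$ and a shift of $k$ show that
\begin{equation}\label{mono}
\chi(z+\omega_\gamma)=M_\gamma\,\chi(z).
\end{equation}

\begin{thm}[{\cite[Main Theorem, Theorem 3.7 and \S4.2]{I}}]\label{thm:iwaki}
Let $\p_t$ act at fixed $x,\nu,\rho$. The formal series $H=\hbar^2\p_t\log\tau$, $q=-\p_tH$, $p=\hbar\p_tq$ satisfy $\PI$ and $H=p^2/2-2q^3-tq$. The series $\Psi_\pm$ solve \eqref{lax}, with $[\Psi_+,\Psi_-]=1$. Moreover
\begin{equation}\label{bpz}
(\hbar^2\p_x^2-2\hbar^2\p_t-4x^3-2tx)(Z\psi_\pm)=0 .
\end{equation}
\end{thm}

\subsection{Borel summation and Stokes graphs}
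A Laurent series $f=\sum f_m\hbar^m$ is \emph{summable in the direction $\vt$} if there is a holomorphic function $\cS_\vt f$ on a sector $|\arg\hbar-\vt|<\pi/2+\epsilon$, $0<|\hbar|<\epsilon$, with
\[
\Bigl|\cS_\vt f-\sum_{m<N}f_m\hbar^m\Bigr|\le C^{N+1}N!\,|\hbar|^N\qquad(N\ge0).
\]
By Watson's theorem this holds if and only if the Borel transform $\hat f(\zeta)=\sum_{m\ge0}f_{m+1}\zeta^m/m!$ converges and continues, with exponential growth, to a sector around $e^{i\vt}\bR_{>0}$. The function $\cS_\vt f$ is then the Borel--Laplace sum \cite{Bal}.

If the coefficients depend holomorphically on parameters, we require the estimates to be locally uniform. Summation then commutes with products, with inversion of units, with differentiation and compact integration in the parameters, and with shifts such as $\nu\mapsto\nu+\hbar$. Prefactors such as $e^{F_0/\hbar^2}$ and $e^{S/\hbar}$ are left untouched.

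If $\vt$ is regular, every Stokes curve tends to a pole of $Q\,dx^2$ (\cite{St}, \cite[Lemma 3.1]{BS}). A Stokes curve has two lifts to $\Sigma$. We call the lift on which $e^{-i\vt}\int_{r_j}y\,dx$ is positive a \emph{dominant ray}, and the other one a \emph{recessive ray}.

\section{Borel summability of the topological recursion}\label{sec:sum}

\subsection{Statement}
In this section $Q$ may vary in a holomorphic family with fixed pole orders, and all estimates are locally uniform in the family.

\begin{thm}\label{thm:sum}
Let $\vt$ be regular.
\begin{itemize}
\item[(i)] $T(v)$ is summable in the direction $\vt$. The sum is entire in $v$, for $\hbar$ in a sector independent of $v$.
\item[(ii)] The same holds for $K(z,z';v)$ if $z\ne z'$ on $\Sigma$, the point $z$ is not in the closure of a dominant ray, and $z'$ either is not in the closure of a recessive ray or is a multiple pole of $y\,dx$.
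\item[(iii)] Each series $Z(\nu+k\hbar)$, expanded at fixed $\nu$, is summable. The series
$\sum_ke^{2\pi ik\cdot\rho/\hbar}\,\cS_\vt[Z(\nu+k\hbar)]$
converges absolutely to $\cS_\vt\tau$ for every $\rho\in\bC^h$.
\end{itemize}
\end{thm}

\subsection{The Airy curve}
Near $r_j$ choose a coordinate $w$ with $\int_{r_j}y\,dx=\frac23w^3$. Then $W_{0,1}$ and the involution are those of the Airy curve $x=w^2$, $y=w$. Let $W^{\Ai}_{g,n}$ be the correlators of that curve, with $W^{\Ai}_{0,2}=dw\,dw'/(w-w')^2$. For a power series $f(w)$ put
\[
Z^{\Ai}[f]=\exp\Bigl(\sum_{n\ge1,\ 2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\Res_{w_1=0}\cdots\Res_{w_n=0}f(w_1)\cdots f(w_n)\,W^{\Ai}_{g,n}\Bigr).
\]
Let $\Gamma=\{w:w^3\ge0\}$, a union of three half-lines.

\begin{prop}\label{prop:airy}
For ${\rm Re}\,\hbar>0$ there is a complex measure $\mu_\hbar(w,w')$ on $(-\Gamma)\times\Gamma$, depending holomorphically on $\hbar$, with the following properties.
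\begin{itemize}
\item[(a)] For $r>0$ we have $\int F\,d\mu_{r^3\hbar}=r\int F(rw,rw')\,d\mu_\hbar$. The moment $\int w^mw'^n\,d\mu_\hbar$ is a constant times $\hbar^{(m+n+1)/3}$, and it vanishes unless $3$ divides $m+n+1$.
\item[(b)] For $|\arg\hbar|\le\pi/2-\delta$ there are $c,C>0$, depending only on $\delta$, such that
\[
\int e^{c(|w|^3+|w'|^3)/|\hbar|}\,d|\mu_\hbar|\le C|\hbar|^{1/3}.
\]
\item[(c)] If Taylor series are integrated term by term, then
\[
Z^{\Ai}[f]=\sum_{n\ge0}\frac1{n!}\int\det\Bigl[\frac{e^{f(w_i)-f(w_l')}-1}{w_i-w_l'}\Bigr]_{i,l=1}^n\prod_{i=1}^nd\mu_\hbar(w_i,w_i').
\]
\end{itemize}
\end{prop}

The proof is given in Appendix \ref{app:airy}.

\subsection{The formal Fredholm expansion}\label{ss:formal}
Let
\[
R(z,z')=\frac{\theta(v+\fu(z)-\fu(z'))}{\theta(v)E(z,z')}
\]
be the Szeg\H o kernel. In the charts at the $r_j$ we trivialize it by $\sqrt{dw}\sqrt{dw'}$. Let $R^\circ=R-1/(w-w')$ if both points lie in the same chart, and $R^\circ=R$ otherwise. Below, integration over a pair $(w_i,w_i')$ includes the sum over the chart to which both points belong.

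\begin{prop}\label{prop:formal}
Put $w_0=z$ and $w_0'=z'$; these two points are not assigned to any chart. With term-by-term integration,
\begin{equation}\label{fred}
T=\theta(v)\sum_{n\ge0}\frac1{n!}\int\det[R^\circ(w_i,w_l')]_{i,l=1}^n\,d\mu_\hbar^{\otimes n},\qquad
K=\theta(v)\sum_{n\ge0}\frac1{n!}\int\det[R^\circ(w_i,w_l')]_{i,l=0}^n\,d\mu_\hbar^{\otimes n}.
\end{equation}
\end{prop}

\begin{proof}
Let $\xi=(\xi_j)$ be power series in the charts, without constant terms. Let $\mathbb E$ be the expectation on polynomials in their coefficients defined by Wick's rule with
\[
\mathbb E[d\xi_j(w)\,d\xi_l(w')]=W_{0,2}-\delta_{jl}W^{\Ai}_{0,2}.
\]
By \cite{E} and \cite[Theorem 3.7]{DOSS}, $W_{g,n}$ is a sum over connected stable graphs. The vertices carry Airy correlators, the edges carry the double primitive of this covariance, and the leaves carry $\int^wW_{0,2}(z_i,\cdot)$. They are paired by residues. In generating form, for any germs $f=(f_j)$,
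\begin{equation}\label{graph}
\mathbb E\prod_jZ^{\Ai}[\xi_j+f_j]=\exp\Bigl(\sum_{n\ge0,\ 2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\Res\cdots\Res\ f\cdots f\ W_{g,n}\Bigr),
\end{equation}
with residues summed over all $r_j$.

The terms with $n=0$ follow from those with $n=1$. Indeed, by the dilaton equation, a leaf $\frac23w^3$ attached to a vertex of type $(g',n')$ multiplies it by $2-2g'-n'$, and these numbers add up to $2-2g$. The graph with no edge contributes zero, because $W^{\Ai}_{g,1}$ is a multiple of $dw/w^{6g-2}$.

For $2g-2+n>0$, the form $W_{g,n}$ has poles only at the $r_j$, no residues and no $A$-periods. Hence the right side of \eqref{graph} equals $\cG(c)$ when $df=\int_cW_{0,2}$. For a polynomial $P$ in the coefficients of $f$, define
\[
\langle P\rangle=\frac1{E(z,z')}\sum_ke^{2\pi ik\cdot(v+\fu(z)-\fu(z'))+\pi ik\cdot\Pi k}\ \mathbb E\,P\Bigl[\xi+2\pi ik\cdot\fu+\log\frac{E(z,\cdot)}{E(z',\cdot)}\Bigr].
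\]
Then $K=\langle\prod_jZ^{\Ai}[f_j]\rangle$.

Let $N_f(w,w')$ be $e^{f(w)-f(w')}/(w-w')$ for points in the same chart, and $0$ otherwise. By Proposition \ref{prop:airy}(c),
\[
\prod_jZ^{\Ai}[f_j]=\sum_n\frac1{n!}\int\det[(N_f-N_0)(w_i,w_l')]\,d\mu_\hbar^{\otimes n}.
\]
Call a set of points \emph{balanced} if each chart contains as many $w_i$ as $w_l'$. For such a set, $\det N_f$ is $\exp\sum_i(f(w_i)-f(w_i'))$ times a product of Cauchy determinants. Wick's rule replaces this product by the corresponding product of prime forms, and the sum over $k$ produces a theta function. With all indices on the right running from $0$ to $n$, we get
\begin{equation}\label{fay}
\langle\det N_f\rangle=\theta\Bigl(v+\sum_i\bigl(\fu(w_i)-\fu(w_i')\bigr)\Bigr)\frac{\prod_{i<l}E(w_i,w_l)E(w_l',w_i')}{\prod_{i,l}E(w_i,w_l')}=\theta(v)\det[R(w_i,w_l')].
\end{equation}
The last equality is Fay's identity \cite[Corollary 2.19]{Fay}.

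Now expand $\det(N_f-N_0)$ into products of a minor of $N_0$ and the complementary minor of $N_f$. A nonzero minor of $N_0$ is balanced, and therefore so is its complement. Applying \eqref{fay} to each complement and summing, we obtain $\theta(v)\det[R-N_0]=\theta(v)\det R^\circ$. This proves the formula for $K$. For $T$, omit $z$ and $z'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sum}}
We continue the inverse of each coordinate $w$ along the dominant and recessive rays, keeping the chart label. Since the Stokes curves have infinite flat length, $R^\circ(\lambda w,\lambda w')$ is then defined on all of $(-\Gamma)\times\Gamma$ for $\lambda=e^{i\vt/3}$.

\begin{lem}\label{lem:bound}
Let $\theta(v)\neq0$. There are $\epsilon,d>0$ such that, for $(w,w')\in(-\Gamma)\times\Gamma$, the function $R^\circ(\lambda w,\lambda w')$ is holomorphic in the sector $|3\arg\lambda-\vt|<\epsilon$, and
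\[
|R^\circ(\lambda w,\lambda w')|\le C(1+|\lambda w|)^d(1+|\lambda w'|)^d .
\]
The same holds for $R(z,\lambda w')$ and $R(\lambda w,z')$, with $z,z'$ as in Theorem \ref{thm:sum}(ii).
\end{lem}

\begin{proof}
Let $\kappa$ be a local coordinate at the pole of $y\,dx$ where a ray ends. Far out, the ray is surrounded by a sector of the $w$-plane on which $\kappa$ is holomorphic. On this sector $\kappa\sim c\,w^{-3/k}$ if the pole has order $k+1\ge2$, and $\kappa\sim c\exp(2w^3/3\varrho)$ if it is simple with residue $\varrho$. It follows that nearby phases and nearby curves are regular too, and that the continuation is holomorphic in $\lambda$ and in $Q$. It also follows that $d\kappa/dw$ and $\fu$ are bounded.

A dominant and a recessive ray of the same phase can meet only at a common initial point, since otherwise they form a Stokes segment. At a common initial point $R^\circ$ is holomorphic. So we need only consider two points tending to the same pole, where $R=O(1/|\kappa-\kappa'|)$.

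A simple pole is reached by rays of one type only, determined by the sign of ${\rm Re}(e^{-i\vt}\varrho)$. At a pole of order $k+1\ge2$, the tangents of rays of different types differ by an odd multiple of $\pi/k$. Hence $|\kappa-\kappa'|\ge c\max(|\kappa|,|\kappa'|)$, which gives a polynomial bound. If $z'$ is this pole, then $R(\lambda w,z')=O(1/|\kappa|)$. The remaining cases are bounded.
\end{proof}

Let $\Delta_n$ be $\theta(v)$ times the $n$-th determinant in either series of \eqref{fred}, as a function of $\mathbf w=(w_1,w_1',\dots,w_n,w_n')$. Hadamard's inequality gives
\begin{equation}\label{had}
|\Delta_n(\mathbf w)|\le C^{n+1}n^{n/2}\prod_{i=1}^n(1+|w_i|)^d(1+|w_i'|)^d .
\end{equation}
This holds on the rotated rays of Lemma \ref{lem:bound}, and on a polydisc $\|\mathbf w\|\le\delta$ for the maximum norm, with $\delta$ independent of $n$. By Fay's identity and the expansion into minors, $\Delta_n$ is entire in $v$. The maximum principle on small circles avoiding $\{\theta=0\}$ therefore extends \eqref{had} to all compact sets of $v$.

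For $\lambda$ as in the lemma and ${\rm Re}(\hbar/\lambda^3)>0$, consider the series of actual integrals
\begin{equation}\label{actual}
\sum_{n\ge0}\frac{\lambda^n}{n!}\int\Delta_n(\lambda\mathbf w)\,d\mu_{\hbar/\lambda^3}^{\otimes n}(\mathbf w).
\end{equation}
By \eqref{had} and Proposition \ref{prop:airy}(b), it converges and is holomorphic in $\hbar$, $\lambda$, $v$ and the other parameters. By Proposition \ref{prop:airy}(a) it is invariant under $\lambda\mapsto r\lambda$ for $r>0$, so it does not depend on $\lambda$. Thus it defines one function on the sector $|\arg\hbar-\vt|<\pi/2+\epsilon$.

To estimate it, take $|\lambda|=1$, $|\hbar|\le1$, and $\arg(\hbar/\lambda^3)$ in a compact subset of $(-\pi/2,\pi/2)$. Let $P_{n,k}$ be the part of the Taylor series of $\Delta_n$ of total degree less than $k$. Cauchy's estimates on complex lines through $0$ bound the homogeneous part of degree $j$ by $C^{n+1}n^{n/2}(\|\mathbf w\|/\delta)^j$. Treating $\|\mathbf w\|\le\delta/2$ and $\|\mathbf w\|>\delta/2$ separately, we see that $|\Delta_n-P_{n,k}|$ is bounded on the rays by $(2\|\mathbf w\|/\delta)^k$ times the right side of \eqref{had}, with a larger $C$. Furthermore
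\[
\|\mathbf w\|^k\le\lceil k/3\rceil!\,(2|\hbar|/c)^{k/3}\exp\bigl(c\|\mathbf w\|^3/2|\hbar|\bigr).
\]
By Proposition \ref{prop:airy}(b), replacing $\Delta_n$ by $P_{n,k}$ therefore changes the $n$-th term of \eqref{actual} by at most
\[
\frac{n^{n/2}}{n!}\,C^{n+k+1}\,\lceil k/3\rceil!\,|\hbar|^{(n+k)/3}.
\]
Choose $k=\max(3N-n,0)$. The errors then add up to at most $C^{N+1}N!\,|\hbar|^N$. A monomial of degree $j$ contributes a multiple of $\hbar^{(n+j)/3}$, so the polynomials $P_{n,k}$ give exactly the terms of order less than $N$ in \eqref{fred}. Hence \eqref{actual} is the Borel sum. This proves (i) and (ii).

The function $\cS_\vt T$ is entire and $\bZ^h$-periodic in $v$, so its Fourier series converges absolutely on $\bC^h$. Its coefficients are integrals over $[0,1]^h$, and hence are the Borel sums of the Fourier coefficients of $T$. By \eqref{tauT} this is (iii). \qed

\section{Main results: the analytic $\tau$-function and the direct monodromy problem}\label{sec:main}

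\subsection{Statement of the main results}
We return to \eqref{curve} and assume that $\vt$ is regular at $(t_*,\nu_*)$. We write
\[
\cS=\cS_\vt,\qquad\cZ=\cS Z,\qquad\cT=\cS\tau,\qquad a=\nu/\hbar,\qquad b=\rho/\hbar .
\]
A branch of $\psi_\pm$ or $\Psi_\pm$ is called \emph{dominant} on a Stokes curve if $\pm z(x)$ lies on the dominant ray, and \emph{recessive} otherwise. The first theorem contains both conjectures of \cite[\S5.2]{I}.

\begin{thm}\label{thm:voros}
The series $Z$ is summable in the direction $\vt$. So is every branch of $\psi_\pm$ on every Stokes region, and the sums satisfy \eqref{bpz}. Let a Stokes curve $C$ issuing from $e$ separate regions ${\rm I}$ and ${\rm II}$, with ${\rm II}$ following ${\rm I}$ counterclockwise around $e$. The sum of a recessive branch has no jump across $C$. For a dominant branch $\psi$,
\begin{equation}\label{voros}
(\cS\psi)^{\rm I}=(\cS\psi)^{\rm II}+(\cS\tilde\psi)^{\rm II},
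\end{equation}
where $\tilde\psi$ is the term-wise continuation of $\psi$ once clockwise around $e$.
\end{thm}

For a Stokes curve $C$ tending to $\infty$, let $\gamma_C$ be the cycle which comes from $\infty$ along the dominant ray and returns along the recessive ray.

\begin{thm}\label{thm:global}\hspace{0pt}
\begin{itemize}
\item[(i)] There is an entire function $\cZ_1$ on $\bC^2$ with $\cZ=\hbar^{-1/10}\cZ_1(\hbar^{-4/5}t,\nu/\hbar)$. Each sum $\cS(Z\psi_\pm)$ extends to an entire function of $(x,t,\nu)$.
\item[(ii)] The expansions
\[
\cT=\sum_{k\in\bZ}e^{2\pi ik\rho/\hbar}\cZ(t,\nu+k\hbar),\qquad
\cT\cdot\cS\Psi_\pm=\sum_{k\in\bZ}e^{2\pi ik\rho/\hbar}\,\cS(Z\psi_\pm)(x,t,\nu+k\hbar)
\]
converge absolutely and locally uniformly for $(x,t,\nu,\rho)\in\bC^4$. For every $(\nu,\rho)$, the function $\cT$ is a $\tau$-function of $\PI$, and $\cS\Psi_\pm$ is a basis of solutions of \eqref{lax}.
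\item[(iii)] The Stokes multipliers are
\begin{equation}\label{mult}
s_\ell=-i\sum_{C\to d_\ell}M_{\gamma_C},
\end{equation}
where the sum is over the Stokes curves asymptotic to $d_\ell$.
\item[(iv)] Every solution of $\PI$ is obtained in this way from one of the five base curves $(\varepsilon^4t_*,\varepsilon^6u_*)$, where $\varepsilon^5=1$ and $u_*=u(t_*,\nu_*)$.
\end{itemize}
\end{thm}

A primitive cycle $mA+nB$ has $-(-1)^{m+n}=(-1)^{mn}$. So \eqref{mult} is the formula predicted in \cite[\S5.3]{I}.

\subsection{Proof of the main results}

\subsubsection{The connection formula}
Theorem \ref{thm:sum} and \eqref{chi} show that $\tau$ is summable, and that $\tau\Psi_\pm$ is summable wherever $\pm z(x)$ is off the dominant rays. In particular a recessive branch is summable across a Stokes curve. Since
\begin{equation}\label{zero}
Z=\int_0^1\tau\,dv,\qquad Z\psi_\pm=\int_0^1\tau\Psi_\pm\,dv,
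\end{equation}
the same holds for $Z$ and $\psi_\pm$.

For $v$ near $[0,1]$ we have $\theta(v)\ne0$, so we may divide by $\tau$. The identities of Theorem \ref{thm:iwaki} then hold for the sums. Thus, for small $\hbar$, the function $\cT$ is a $\tau$-function, and each $\cS\Psi_\pm$ is a solution of \eqref{lax}, hence entire in $x$.

To prove \eqref{voros} we use a Wronskian version of Voros' single-valuedness argument \cite{V}. Suppose that $z(x)\to\omega_\gamma/2$ as $x\to e$. A clockwise turn around $e$ sends $z$ to $\omega_\gamma-z$ and $y^{-1/2}$ to $iy^{-1/2}$. By \eqref{chi} and \eqref{mono},
\begin{equation}\label{turn}
\tilde\Psi_\pm=-iM_{\pm\gamma}\Psi_\mp .
\end{equation}
Let $\Psi$ be a branch which is dominant on $C$. By \eqref{turn}, $c=[\Psi,\tilde\Psi]$ is a nonzero constant. Let ${\rm III}$ be the third sector at $e$, and put
\[
f_1=(\cS\Psi)^{\rm I},\qquad f_2=(\cS\Psi)^{\rm II},\qquad f_3=(\cS\tilde\Psi)^{\rm I}=(\cS\tilde\Psi)^{\rm II}.
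\]
The last equality holds because $\tilde\Psi$ is recessive on $C$. Computing in ${\rm I}$ and in ${\rm II}$ gives $[f_1,f_3]=[f_2,f_3]=c$.

Continued through ${\rm I}$ or through ${\rm II}$, the branch $\Psi$ is recessive on the next Stokes curve. So on ${\rm III}$ the functions $f_1$ and $f_2$ are the sums of these two continuations. The first continuation is obtained from the second by a clockwise turn, so $[f_1,f_2]=-c$.

Any three solutions satisfy $[f_2,f_3]f_1+[f_3,f_1]f_2+[f_1,f_2]f_3=0$. Hence $f_1=f_2+f_3$, which is \eqref{voros} for $\Psi$. Multiplying by $\cT$ and using \eqref{zero}, we obtain \eqref{voros} for $\psi$. This proves Theorem \ref{thm:voros}.

\subsubsection{The Stokes multipliers}
Fix a small $\hbar$ with $|\arg\hbar-\vt|<\pi/2$. Let $z\to0$ in a closed sector which contains no tangent of a dominant ray. Then $zR(z,0)\to1$, while $zR(z,w')$ tends to $0$ and stays bounded for $w'$ on the dominant rays. Dominated convergence in \eqref{actual}, with $\lambda=e^{i\vt/3}$, gives $z\,\cS K(z,0;v)\to\cS T(v)$.

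Use the branches $z\sim-x^{-1/2}$ and $y^{1/2}\sim\sqrt2x^{3/4}$. By \eqref{chi}, far along $d_\ell$ we have $\cS\Psi_+=Y_\ell$ for odd $\ell$, and $\cS\Psi_-=Y_\ell$ for even $\ell$.

Since $s_\ell=s_{\ell+5}$, we may take $\ell$ even. Move from $d_{\ell-1}$ to $d_{\ell+1}$ along a large circle. The sum of $\Psi_+$ jumps only at the curves $C\to d_\ell$. Along such a curve $z$ runs from $0$ to $\omega_{\gamma_C}/2$. By \eqref{voros} and \eqref{turn}, the jump is $-iM_{\gamma_C}Y_\ell$. This proves \eqref{mult} on an open set of $(t,a,b)$.

Let $s(a,b)$ be the right side of \eqref{mult}. By the identity theorem it maps $\bC^2$ into $\cM$.

\begin{lem}\label{lem:chart}
There is an $\ell$ such that $d_{\ell-1}$ and $d_{\ell+1}$ each receive exactly one Stokes curve, and the two cycles $\gamma_C$ form a basis of $H_1(\Sigma,\bZ)$. A point of $\cM_\ell=\{s\in\cM:s_{\ell-1}s_{\ell+1}\ne0\}$ is determined by $s_{\ell\pm1}$, and $s(\bC^2)=\cM_\ell$. The five sets $\cM_\ell$ cover $\cM$.
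\end{lem}

\begin{proof}
The triples of directions reached from the three branch points are the triangles of a triangulation of the pentagon with vertices $d_\ell$ \cite{BS,St}. Its two diagonals share a vertex $d_\ell$. Each of $d_{\ell\pm1}$ then lies in a single triangle, and these two triangles are different. The two cycles meet only at $\infty$, and transversally, so they form a basis. Hence $(s_{\ell-1},s_{\ell+1})$ takes every value in $(\bC^*)^2$. The relations of $\cM$ express $s_{\ell\pm2}$, and then $s_\ell$, through nonzero $s_{\ell\pm1}$.

Finally, suppose that $s_j=0$ at a point of $\cM$. The relations give $s_{j+2}=s_{j+3}=i$ and $s_{j+1}+s_{j+4}=i$. So $s_{j+1}s_{j+3}\neq0$ or $s_{j+2}s_{j+4}\neq0$.
\end{proof}

\subsubsection{Dependence on the monodromy data}
Let $\delta$ denote the differential in $(a,b)$. The form of \cite{LR,IILZ} is
\begin{equation}\label{form}
\varpi=\frac{H\,dt}{\hbar^2}+\frac15\Bigl(\frac{4t\,\delta H}{\hbar^2}+\frac{3p\,\delta q-2q\,\delta p}{\hbar}\Bigr)-2\pi i\,a\,db .
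\end{equation}

\begin{lem}\label{lem:form}
The formal series of Theorem \ref{thm:iwaki} satisfy $d\log\tau=\varpi$.
\end{lem}

\begin{proof}
The $dt$-components agree. Let $f=\sum_{m\ge m_0}\hbar^mf_m(t,\nu,v)$ be the $da$- or $db$-component of $d\log\tau-\varpi$. Here $\p_b=\p_v$ and $\p_a=\hbar\p_\nu+\Pi\p_v$. By $\PI$ and $dH/dt=-q$, the $t$-derivative of the bracket in \eqref{form} is $5\hbar^{-2}\delta H$. So $f$ is killed by the $t$-derivative at fixed $a,b$, which means that
\[
\p_vf_{m+1}=-\omega_A\,\p_tf_m .
\]
Each $f_m$ has period $1$ in $v$. If $f_m$ is independent of $v$, then $f_{m+1}$ is affine and periodic in $v$, so both sides vanish. By induction, $f$ depends only on $\nu$ and $\hbar$.

Since $\tau(a+1,b)=e^{-2\pi ib}\tau(a,b)$, the series $f$ is invariant under $\nu\mapsto\nu+\hbar$. So it does not depend on $\nu$.

The scaling $(t,\nu,\hbar)\mapsto(\lambda^4t,\lambda^5\nu,\lambda^5\hbar)$ at fixed $v$ multiplies $\tau$ by $\lambda^{-1/2}$, a factor which comes from $F_1$. It leaves $f$ invariant. So $f$ is a constant independent of $\hbar$.

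Finally, $(\hbar,v)\mapsto(-\hbar,-v)$ preserves $\tau$, $H$, $q$ and $p/\hbar$, and changes the signs of $a$ and $b$. It therefore changes the sign of $f$. Hence $f=0$.
\end{proof}

\subsubsection{Completion of the proof}
Form $\varpi$ from the actual solution $q(t;s(a,b))$. By (F2) it is a meromorphic form on $\bC^3$, and it does not involve $\hbar$ when written in the variables $(\hbar^{-4/5}t,a,b)$. Summing Lemma \ref{lem:form} gives $d\log\cT=\varpi$ on an open set. Hence $\varpi$ is closed everywhere.

Near a pole $t=t_0(a,b)$, the closed form $\varpi-d\log(t-t_0)$ has a holomorphic $dt$-component by (F1). Its other components then have holomorphic $t$-derivatives, so they are holomorphic too. Thus $\exp\int\varpi$ is entire on $\bC^3$. Together with the scaling of $\tau$, this shows that $\cT$ is $\hbar^{-1/10}$ times an entire function of $(\hbar^{-4/5}t,a,b)$. For each $(a,b)$ it is a $\tau$-function of $q(t;s(a,b))$.

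At a pole of $q$, equation \eqref{teq} has exponents $-1$ and $2$. So $\cT Y_\ell$ is holomorphic there in $t$, and by Cauchy's formula it is entire in $(x,t,a,b)$. By \eqref{mono}, \eqref{voros} and \eqref{turn}, each $\cS\Psi_\pm$ is a combination of the $Y_\ell$ whose coefficients are Laurent polynomials in $e^{2\pi ia}$ and $e^{2\pi ib}$. Hence $\cT\cdot\cS\Psi_\pm$ is entire, and \eqref{lax} and $[\cS\Psi_+,\cS\Psi_-]=1$ persist.

Let $G$ be $\cT$ or $\cT\cdot\cS\Psi_\pm$. The identities
\begin{equation}\label{qp}
G(a,b+1)=G(a,b),\qquad G(a+1,b)=e^{-2\pi ib}G(a,b)
\end{equation}
hold for the formal series, hence for the sums, hence everywhere. Put $g(a)=\int_0^1G\,db$. This function is entire, and by \eqref{zero} it extends $\cZ$ or $\cS(Z\psi_\pm)$. By \eqref{qp}, the $k$-th Fourier coefficient of $G$ in $b$ is $g(a+k)$. The Fourier series of an entire periodic function converges absolutely and locally uniformly. This proves (i)--(iii) of Theorem \ref{thm:global}.

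The map $(x,y)\mapsto(\varepsilon^2x,\varepsilon^3y)$ preserves $y\,dx$ and rotates the Stokes graph. So the five base curves realize all five values of $\ell$ in Lemma \ref{lem:chart}, and (iv) follows from (F2). \qed

\section{Stokes automorphism and resurgence}\label{sec:res}

\subsection{Statement}
For a polynomial quadratic differential, two points are joined by a unique geodesic, and Stokes segments of one phase form no closed polygon \cite{St}. So the curve \eqref{curve} at $(t_*,\nu_*)$ has at most three Stokes segments over all phases. At most six directions modulo $2\pi$ are not regular, and each has one or two segments. We orient the closed lift $\gamma$ of a segment of phase $\vt$ by $e^{-i\vt}I_\gamma>0$. A superscript $\pm$ refers to the regular directions $\vt\pm\epsilon$, for small $\epsilon>0$.

\begin{thm}\label{thm:stokes}
Suppose that there is exactly one Stokes segment of phase $\vt$, with lift $\gamma=mA+nB$. Put $X=M_{-\gamma}$ and $\eta=\frac1{2\pi i}\log(1+X)$. For $|X|<1$,
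\begin{equation}\label{jumptau}
\cT^-(t,a,b)=\exp\Bigl(\frac{\Li_2(-X)}{2\pi i}-2\pi ima\eta+\pi imn\eta^2\Bigr)\,\cT^+(t,a-n\eta,b-m\eta).
\end{equation}
Moreover
\begin{equation}\label{jumpZ}
\cZ^-=\exp\Bigl(\frac1{2\pi i}\sum_{k\ge1}\frac{1+kD_\gamma}{k^2}e^{-kD_\gamma}\Bigr)\cZ^+ .
\end{equation}
Expanded in powers of $e^{-D_\gamma}=(-1)^{mn}e^{-2\pi ima}e^{-n\p_a}$, the right side converges for all $(t,a)$ if $n\ne0$, and for $|e^{-2\pi ima}|<1$ if $n=0$.
\end{thm}

For $L>0$, let $\Omega(L)$ be the finite set of sums $\sum k_\gamma I_\gamma$ with $k_\gamma\in\bZ_{\ge0}$ and $\sum k_\gamma|I_\gamma|\le L$. Here $\gamma$ runs over the lifts of the Stokes segments of all phases, with both orientations.

\begin{thm}\label{thm:res}
For every smooth curve \eqref{curve} and every $L$, the Borel transform of $e^{-F_0/\hbar^2}Z$ continues analytically along each polygonal path of length less than $L$ which starts at $0$ and then avoids $\Omega(L)$. Moreover, $Z$ is summable in the direction $\vt$, locally uniformly in $(t,\nu)$, if and only if $\vt$ is regular.
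\end{thm}

\subsection{Mutation of the Stokes graph}
Let $\gamma_j$ be the lifts of the one or two segments of phase $\vt$, and put $X_j=M_{-\gamma_j}$. For bounded $v$ we have
\begin{equation}\label{small}
X_j=O(e^{-I_{\gamma_j}/\hbar}).
\end{equation}

\begin{lem}\label{lem:mut}
There are functions $\alpha,\beta,\kappa$ of $X=(X_j)$, holomorphic near $0$ and vanishing at $0$, such that for small $|X_j|$
\begin{equation}\label{mut}
\cT^-(t,a,b)=e^{2\pi ia\beta+\kappa}\,\cT^+(t,a+\alpha,b+\beta).
\end{equation}
For one segment this is \eqref{jumptau}.
\end{lem}

\begin{proof}
We first find $\alpha,\beta$ with $s^-(a,b)=s^+(a+\alpha,b+\beta)$. The infinite Stokes curves of phase $\vt$ persist at the phases $\vt\pm\epsilon$. A curve of phase $\vt+\epsilon$ which starts along a segment turns left at each branch point that it passes, and ends along an infinite curve $C$ of phase $\vt$. For $\vt-\epsilon$ it turns right. Its cycle is $\gamma_C$ minus the sum of the $\gamma_j$ over the segments that it follows.

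Suppose that there is one segment. Then
\[
s_\ell^\pm=-i\sum_{C\to d_\ell}M_{\gamma_C}(1+X)^{\sigma_C^\pm},
\]
summed over the infinite curves of phase $\vt$. Here $\sigma_C^+=1$ if $C$ is the left continuation of the segment at one of its ends, $\sigma_C^-=1$ if it is the right continuation, and $\sigma^\pm_C=0$ otherwise.

At an end of the segment choose $w$ with $e^{-i\vt}\int y\,dx=\frac23w^3$ such that $\gamma$ runs along the real axis in the positive direction. The cycles of the left and right continuations cross it in the directions $e^{-\pi i/3}$ and $e^{\pi i/3}$. The cycles of the curves from the third branch point do not meet $\gamma$. Hence $\sigma_C^+-\sigma_C^-=\langle\gamma_C,\gamma\rangle$ for all $C$. So $s^-$ is obtained from $s^+$ by $M_\mu\mapsto M_\mu(1+X)^{-\langle\mu,\gamma\rangle}$. This gives $\alpha=-n\eta$ and $\beta=-m\eta$.

Suppose that there are two segments. In each of the two directions given by Lemma \ref{lem:chart} for $\vt+\epsilon$, there is exactly one infinite curve $C$ of phase $\vt$. There $s^+_\ell=-iM_{\gamma_C}$ and $s^-_\ell=-iM_{\gamma_C}P_C(X)$, where $P_C$ is a polynomial with $P_C(0)=1$. Define $\alpha,\beta$ by requiring that the shift multiply these two $M_{\gamma_C}$ by $P_C(X)$. By Lemma \ref{lem:chart}, all five multipliers then agree.

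In both cases, all terms of \eqref{form} except the last are pulled back from $\bC\times\cM$. Therefore
\[
d\log\frac{\cT^-(t,a,b)}{\cT^+(t,a+\alpha,b+\beta)}=2\pi i\,d(a\beta)+2\pi i(\alpha\,db-\beta\,da+\alpha\,d\beta).
\]
For one segment the last term is $d\kappa$ with $\kappa=\Li_2(-X)/2\pi i+\pi imn\eta^2$. For two segments, $\gamma_1$ and $\gamma_2$ form a basis. The last term is then a closed form $\sum_jc_j(X)\,d\log X_j$ with $c_j(0)=0$. Comparing Taylor coefficients shows that it equals $d\kappa$ for a holomorphic $\kappa$ with $\kappa(0)=0$.

This proves \eqref{mut} up to a constant factor. The factor is independent of $\hbar$, because $\hbar^{1/10}\cT^\pm$ depend only on $(\hbar^{-4/5}t,a,b)$. Now take $(t,\nu,v)=(t_*,\nu_*,0)$ and let $\hbar\to0$ with $\arg\hbar=\vt$. By \eqref{small}, $\alpha,\beta,\kappa$ are exponentially small. Since $\cT^\pm$ have the same locally uniform expansion, the factor is $1$.
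\end{proof}

\subsection{Proof of Theorems \ref{thm:stokes} and \ref{thm:res}}
The operators $\p_a$, $\p_b+2\pi ia$ and $M_{-\gamma}$ preserve the space of functions satisfying \eqref{qp}. On the zero Fourier mode they act as
\begin{equation}\label{dict}
\p_a,\qquad 2\pi ia,\qquad(-1)^{m+n+mn}e^{-D_\gamma},
\end{equation}
respectively. The last sign is $-1$ for a primitive $\gamma$.

Put $\mathcal D=n\p_a+m(\p_b+2\pi ia)$, which commutes with $X$. Formula \eqref{jumptau} reads
\[
\cT^-=\exp\bigl(\Li_2(-X)/2\pi i-\eta\mathcal D\bigr)\cT^+ .
\]
Since $\cT^+$ is entire, the Taylor series in $X$ converges for $|X|<1$. Integrate it over a horizontal unit segment of the $b$-plane on which $|X|<1$. Such a segment always exists if $n\ne0$. By \eqref{dict} we obtain \eqref{jumpZ}, and Theorem \ref{thm:stokes} is proved.

For a polynomial $P$ in $a,\p_a$ and a cycle $\mu$, write
\[
Pe^{D_\mu}Z=\exp\bigl(F_0/\hbar^2+I_\mu/\hbar\bigr)f_{P,\mu}.
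\]
Then $f_{P,\mu}$ is a Laurent series in $\hbar$, summable in every regular direction. Let $\cA$ be the span of these series at $(t_*,\nu_*)$. We check the hypothesis of Proposition \ref{prop:crit}, where $\Omega_\vt$ is the semigroup generated by the $I_{\gamma_j}$.

Let $\arg\hbar=\vt$ and $t=t_*$, and let $a-\nu_*/\hbar$ and $v$ stay bounded. Regard $X$ on the right of \eqref{mut} as an independent variable in a fixed small polydisc. That side is then holomorphic in $X$ and bounded by $|e^{F_0(t_*,\nu_*)/\hbar^2}|\,e^{C/|\hbar|}$. Its Taylor coefficients are polynomials in $\p_a$ and $\p_b+2\pi ia$ applied to $\cT^+$. Truncate at degree $N$, use \eqref{small}, and take the zero mode. By \eqref{dict},
\[
\cZ^-=\sum_{|k|\le N}P_k(a,\p_a)\,e^{-D_{k\cdot\gamma}}\cZ^++O\bigl(|e^{F_0(t_*,\nu_*)/\hbar^2}|\,e^{(C-cN)/|\hbar|}\bigr).
\]
Here $k\cdot\gamma=\sum k_j\gamma_j$ with $k_j\ge0$, $P_0=1$, and $c,C>0$ do not depend on $N$. Apply $Pe^{D_\mu}$, using Cauchy's estimates in $a$ for the remainder, and take $N$ large. This gives \eqref{hyp}, and the first assertion of Theorem \ref{thm:res} follows.

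It remains to show that $Z$ is not summable if $\vt$ is not regular. For one segment, \eqref{jumpZ} and the estimate above give
\[
\frac{\cZ^-}{\cZ^+}-1\sim(-1)^{mn}e^{\pi in^2\Pi}\,\frac{I_\gamma}{2\pi i\hbar}\,e^{-I_\gamma/\hbar}.
\]
So the lateral sums differ. For two segments, $I_{\gamma_1}$ and $I_{\gamma_2}$ are local coordinates, because $\p_t\phi\ne0$. Keep $I_{\gamma_1}$ fixed and rotate $I_{\gamma_2}$ slightly. This gives arbitrarily close curves with exactly one segment of phase $\vt$, so locally uniform summability fails. \qed

\section{Conclusion and open problems}\label{sec:open}

The topological recursion thus gives convergent representations of all Painlev\'e~I transcendents, together with their monodromy data. The following questions are not settled here.
\begin{enumerate}
\item For general $Q$ we proved summability and convergence only. These suffice to transfer differential identities for $\tau$, such as those coming from \cite{EGF,MO}, to its Borel sum. We have not proved resurgence or \eqref{jumpZ} in that generality. We expect \eqref{jumpZ} to hold for an isolated segment joining distinct zeros.
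\item Simple poles of $Q\,dx^2$ would require a Bessel analogue of Proposition \ref{prop:airy}. For coverings of higher degree the Stokes curves can cross, and Lemma \ref{lem:bound} does not apply.
\item We have not studied the endless continuation of the Borel transform of $\psi_\pm$.
\end{enumerate}

\appendix

\section{Proof of Proposition \ref{prop:airy}}\label{app:airy}

\subsection{The Airy kernel}
For $|\arg(-z)|<\pi/3$ put
\[
\mathsf a(z)=2\sqrt\pi\,(-z)^{1/2}e^{-2z^3/3}\Ai(z^2),\qquad
\mathsf c(z)=-2\sqrt\pi\,(-z)^{-1/2}e^{-2z^3/3}\Ai'(z^2),
\]
and extend both to $\bC\setminus\Gamma$ as functions of $z^3$. At infinity $\mathsf a\sim1+\frac5{48}z^{-3}+\cdots$ and $\mathsf c\sim1-\frac7{48}z^{-3}+\cdots$, uniformly up to $\Gamma$. For $z\notin\Gamma$ and $z'\notin-\Gamma$ define
\[
\mathsf K(z,z')=\frac{z\,\mathsf c(z)\mathsf a(-z')+z'\mathsf a(z)\mathsf c(-z')}{z^2-z'^2},\qquad
\mathsf K_\hbar(z,z')=\hbar^{-1/3}\mathsf K(\hbar^{-1/3}z,\hbar^{-1/3}z').
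\]
The numerator vanishes at $z'=-z$. At $z'=z$ it equals $2z$, by the Wronskian relation. So $\mathsf G=\mathsf K-1/(z-z')$ is holomorphic. Also $\mathsf G(z,z')=\mathsf G(-z',-z)$.

We use the following known facts \cite{Ko,EO,BY,Zh}. The series $Z^{\Ai}[\sum t_kw^k]$ is the Kontsevich--Witten $\tau$-function. It is a KP $\tau$-function in the times $t_k$, and its two-point specialization is
\begin{equation}\label{twopt}
Z^{\Ai}\Bigl[\log\frac{z-w}{z'-w}\Bigr]=(z-z')\,\mathsf K_\hbar(z,z'),
\end{equation}
with $\mathsf a,\mathsf c$ replaced by their asymptotic series.

The Schur coefficients of a KP $\tau$-function with constant term $1$ satisfy Giambelli's formula, as do the Schur functions. For $f=\sum t_kw^k$, the hook Schur functions have the generating series
\[
\sum_{m,n\ge0}(-1)^ns_{(m|n)}(t)\,w^mw'^n=\frac{e^{f(w)-f(w')}-1}{w-w'} .
\]
By the Cauchy--Binet formula, (c) therefore holds for any linear functional whose value $A_{mn}$ on $w^mw'^n$ is $(-1)^n$ times the coefficient of $s_{(m|n)}$ in $Z^{\Ai}$. For $f$ as in \eqref{twopt}, the generating series equals $(z-z')/((z'-w)(z-w'))$, which has rank one. Hence the $A_{mn}$ are determined by
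\begin{equation}\label{moments}
\mathsf K_\hbar(z,z')-\frac1{z-z'}\sim\sum_{m,n\ge0}A_{mn}\,z'^{-m-1}z^{-n-1}.
\end{equation}
In particular $A_{mn}$ is a constant times $\hbar^{(m+n+1)/3}$, and it vanishes unless $3$ divides $m+n+1$.

\subsection{The measure}
Orient $\Gamma$ outwards. The connection formula for $\Ai$ shows that the boundary values of $V=(\mathsf a,z\mathsf c)$ on $\Gamma$ satisfy
\[
V_{\rm right}(s)-V_{\rm left}(s)=ie^{-4s^3/3}V(-s).
\]
For fixed $z'\notin\pm\Gamma$, the function $\mathsf G$ is bounded near $z=0$ and is $O(1/z)$ at infinity. Cauchy's formula gives
\[
\mathsf G(z,z')=\frac1{2\pi}\int_\Gamma e^{-4s^3/3}\,\frac{\mathsf K(-s,z')}{z-s}\,ds .
\]
By the symmetry of $\mathsf G$ and continuity, the same formula gives, for $s\in\Gamma\setminus\{0\}$,
\[
\mathsf K(-s,z')=-\frac1{z'+s}-\frac1{2\pi}\int_\Gamma e^{-4s'^3/3}\,\frac{\mathsf K(-s',s)}{z'+s'}\,ds' .
\]
We therefore define
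\begin{equation}\label{mu}
\int F\,d\mu_\hbar=-\frac1{2\pi}\int_\Gamma F(-s,s)\,e^{-\frac{4s^3}{3\hbar}}ds
-\frac1{4\pi^2}\int_\Gamma\!\int_\Gamma F(-s',s)\,e^{-\frac{4(s^3+s'^3)}{3\hbar}}\,\mathsf K_\hbar(-s',s)\,ds\,ds'.
\end{equation}

For $s,s'\in e^{i\alpha}\Gamma$ with $|\alpha|\le\pi/6$ we claim that, for some $d$,
\[
|\mathsf K(-s',s)|\le C\,\frac{(1+|s|+|s'|)^d}{|s|+|s'|}.
\]
If $s$ and $s'$ lie on different half-lines, this follows from $V(-s)=O(|s|^{1/2}(1+|s|))$ and $|s^2-s'^2|\ge c(|s|+|s'|)^2$. If they lie on the same half-line, then near the origin $\mathsf K(-s',s)$ is $(ss')^{1/2}$ times a holomorphic function. Away from the origin, the divided difference is bounded by Cauchy's estimates. This proves the claim.

The bound is locally integrable in two real dimensions. After rescaling $s,s'$ by $|\hbar|^{1/3}$, it gives (b) and the holomorphic dependence on $\hbar$. The scaling law in (a) is clear from \eqref{mu}.

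Combining the two Cauchy integrals, we find
\[
\mathsf G(z,z')=\int\frac{d\mu_1(w,w')}{(z'-w)(z-w')} .
\]
Expand for large $z,z'$ and compare with \eqref{moments}. This shows that the moments of $\mu_\hbar$ are the $A_{mn}$ for $\hbar=1$. By scaling and analyticity the same holds for all $\hbar$. This proves (a) and (c). \qed

\section{A criterion for endless continuation}\label{app:crit}

The following argument uses two standard devices of resurgence theory, majors and the filtration of singularities by length \cite{CNP}.

\begin{prop}\label{prop:crit}
Let $\Theta$ be a finite set of directions. For $\vt\in\Theta$ let $\Omega_\vt\subset e^{i\vt}\bR_{>0}$ be a finitely generated additive semigroup. Let $\cA\subset\bC((\hbar))$ be a vector space of series which are summable in every direction outside $\Theta$. Suppose that for each $f\in\cA$ and $\vt\in\Theta$ there are $f_\omega\in\cA$, $\omega\in\Omega_\vt$, such that for every $L$
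\begin{equation}\label{hyp}
\cS_{\vt-0}f=\cS_{\vt+0}f+\sum_{|\omega|\le L}e^{-\omega/\hbar}\,\cS_{\vt+0}f_\omega+O(e^{-L/|\hbar|})\qquad(\hbar\to0,\ \arg\hbar=\vt).
\end{equation}
Let $\Omega(L)$ be the set of sums $\omega_1+\dots+\omega_k$, $k\ge0$, with $\omega_i\in\bigcup_\vt\Omega_\vt$ and $\sum|\omega_i|\le L$. Then for $f\in\cA$ the Borel transform $\hat f$ continues along every polygonal path of length less than $L$ which starts at $0$ and then avoids $\Omega(L)$.
\end{prop}

\begin{proof}
By summability, $\hat f$ has a principal branch which is holomorphic near $0$ and off the rays $e^{i\vt}\bR_{>0}$, $\vt\in\Theta$.

\emph{Crossing one ray.} We may take $\vt=0$. Fix $L$, a small $\alpha>0$ and a large $w_0$. For ${\rm Re}\,\zeta<0$ put
\[
\Phi_\pm f(\zeta)=\frac1{2\pi i}\int_{w_0}^\infty e^{\zeta w}\,(\cS_{\pm\alpha}f)(1/w)\,dw .
\]
Insert the Laplace integral for $\cS_{\pm\alpha}f$. Up to a meromorphic function whose only pole is at $0$,
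\[
\Phi_\pm f(\zeta)=\frac1{2\pi i}\int_0^{e^{\pm i\alpha}\infty}\frac{\hat f(\zeta')e^{(\zeta-\zeta')w_0}}{\zeta'-\zeta}\,d\zeta' .
\]
So $\Phi_\pm f$ extends to the plane cut along $e^{\pm i\alpha}\bR_{\ge0}$, and its upper boundary value exceeds the lower one by $\hat f$. On the plane with all the corresponding cuts removed, consider
\[
G(\zeta)=\Phi_-f(\zeta)-\Phi_+f(\zeta)-\sum_{\omega\le L}\Phi_+f_\omega(\zeta-\omega).
\]
By \eqref{hyp}, its restriction to ${\rm Re}\,\zeta<0$ extends to a function $G_0$ holomorphic on ${\rm Re}\,\zeta<L$.

We now add up the jumps. For $-\alpha<\arg\zeta<0$ we get $G-G_0=\hat f$. Just above a point $\zeta_0\in(0,L)\setminus\Omega_0$ we get
\begin{equation}\label{cross}
G-G_0=\hat f(\zeta)+\sum_{\omega<\zeta_0}\hat f_\omega(\zeta-\omega),
\end{equation}
with principal branches. But $G-G_0$ is holomorphic near $\zeta_0$. So $\hat f$ continues from below across $\zeta_0$, and becomes \eqref{cross}. This relation is triangular with respect to $\omega$ and holds for all elements of $\cA$. Inverting it gives a formula of the same shape for crossing from above.

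\emph{Following a path.} On the rays, give principal branches their boundary values from the counterclockwise side. Parametrize the path by arc length $s$. We claim that at time $s$ the continuation is a finite sum of principal branches $\hat g(\zeta-\omega)$, where $g\in\cA$, $\omega=\omega_1+\dots+\omega_k$ and
\[
\sum_i|\omega_i|+|\zeta(s)-\omega|\le s .
\]
This is true at $s=0$, and the inequality persists as $s$ grows. When the path reaches or leaves a cut of such a term, \eqref{cross} or its inverse adds finitely many terms centered at points $\omega+\omega'$. These satisfy $|\omega'|+|\zeta(s)-\omega-\omega'|=|\zeta(s)-\omega|$, so the inequality holds for them too.

All centers thus lie in the finite set $\Omega(L)$, which the path avoids. All cuts belong to a finite family of rays, and a polygonal path meets this family in finitely many points and intervals. So the process reaches the end of the path after finitely many steps.
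\end{proof}

\end{document}
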